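\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\X{{\cal X}}
\def\one{{\bf 1}}
\def\proof{\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\medskip}

\title{Blocking measures for asymmetric exclusion processes:\\
a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a translation invariant exclusion process on $\Z$, with jump
rates having a finite first moment, has an invariant blocking measure if and
only if the mean jump is positive and the jumps to the left have a finite
second moment. If the mean is positive and this second moment is infinite,
then there is no invariant profile measure either. Together with a theorem of
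Bramson, Liggett and Mountford, this determines all invariant measures in the
irreducible case, and it shows that nonblocking invariant profile measures
never occur there. The proofs rest on an entropy estimate and on a Lyapunov
function for a second class particle.

\medskip\noindent
{\bf Key words:} exclusion process, blocking measure, profile measure, second
class particle.\quad {\bf AMS Classification:} 60K35, 60J27.
\end{abstract}

\section{Introduction}

Let $\eta_t$ be the exclusion process on $\{0,1\}^\Z$ whose generator acts on
local functions by
\begin{equation}\label{gen}
 Lf(\eta)=\sum_{x,y\in\Z}a(y-x)\,\eta(x)(1-\eta(y))\,[f(\eta^{x,y})-f(\eta)],
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. We
always assume that $a\ge0$, $a(0)=0$ and $0<\|a\|:=\sum_ka(k)<\infty$. Put
\begin{equation}
 m_\pm=\sum_{k\ge1}k\,a(\pm k),\qquad m=m_+-m_-,\qquad
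 \sigma=\sum_{k\ge1}k^2a(-k).
\end{equation}
The mean $m\in(-\infty,\infty]$ will be used only when $m_-<\infty$. Let
\begin{equation}
 \X_n=\Bigl\{\eta:\ \sum_{x\le n}\eta(x)=\sum_{x>n}(1-\eta(x))<\infty\Bigr\},
 \qquad \X=\bigcup_{n\in\Z}\X_n .
\end{equation}
The sets $\X_n$ are countable, disjoint, and translates of one another. A
probability measure $\nu$ is a {\it blocking measure} if $\nu(\X)=1$. It is a
{\it profile measure} if $\nu(\eta(x)=1)$ tends to $0$ as $x\to-\infty$ and to
$1$ as $x\to+\infty$. Every blocking measure is a profile measure. We ask for
which rates $a$ there are invariant measures of these two kinds.

For nearest neighbor jumps with $m>0$ there are explicit reversible blocking
measures, and the existence question for other rates was posed by Liggett
\cite{L}. Ferrari, Lebowitz and Speer \cite{FLS} proved a comparison theorem:
if the process with rates $\bar a$ has an invariant blocking measure, and
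\begin{equation}\label{fls}
 a(j)\ge\bar a(k)\quad\hbox{and}\quad a(-k)\le\bar a(-j)
 \qquad\hbox{whenever } 1\le j\le k,
\end{equation}
then so does the process with rates $a$. Bramson and Mountford \cite{BM} then
proved existence for all rates of finite range with $m>0$.

The strongest results that we know for infinite range are those of Bramson,
Liggett and Mountford \cite{BLM}; see also the summary in \cite[Section 1]{BL}.
They assume that $m_\pm<\infty$, that $m>0$, and that the random walk with
rates $a$ is irreducible. They show that $\sigma<\infty$ is necessary for an
invariant blocking measure to exist. They prove existence when $a(k)$ and
$a(-k)$ are both decreasing in $k\ge1$ and, in addition, either the left tail
has slightly more than three moments, or $\sigma<\infty$ and $a(-k)\le a(k)$
for all $k\ge1$. They also prove the following dichotomy, in which $\nu_\rho$
is the product measure of density $\rho$.
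\begin{quote}
(D) The extremal invariant measures are either the $\nu_\rho$, $0\le\rho\le1$,
alone, or these together with the translates of one profile measure.
\end{quote}
This leaves two questions. Do $m>0$ and $\sigma<\infty$ suffice for a blocking
measure? Can the profile measure in (D) fail to be blocking, as it would have
to if it existed when $\sigma=\infty$? The second is singled out as an
important open problem by Bramson and Liggett \cite{BL}. Our main result
answers both.

\begin{thm}\label{main}
{\rm(a)} If $\sigma<\infty$ and $0<m\le\infty$, then $\eta_t$ has an invariant
blocking measure.

{\rm(b)} Suppose that $m_\pm<\infty$. If $\eta_t$ has an invariant blocking
measure, then $m>0$. If $m>0$ and $\eta_t$ has an invariant profile measure,
then $\sigma<\infty$.

In particular, when $m_\pm<\infty$, an invariant blocking measure exists if and
only if $m>0$ and $\sigma<\infty$.
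\end{thm}

No monotonicity or irreducibility is assumed. The proof does not use
\cite{FLS,BM,BLM}, so it includes a new proof of the theorem of \cite{BM}. The
first assertion of (b) is essentially known and is included for completeness.
Combining the theorem with (D) gives the following classification.

\begin{cor}\label{class}
Suppose that $m_\pm<\infty$, that $m>0$, and that the walk with rates $a$ is
irreducible. If $\sigma=\infty$, the extremal invariant measures are exactly
the $\nu_\rho$. If $\sigma<\infty$, they are exactly the $\nu_\rho$ and the
translates of one blocking measure. In either case every invariant profile
measure is a blocking measure.
\end{cor}

When $m=0$ only the $\nu_\rho$ occur \cite[p.~391]{L}, and the case $m<0$
follows by reflection. Thus all irreducible rates with a finite first moment
are covered. The hypothesis $m_+<\infty$ cannot be removed from (b): for
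$a(k)\asymp k^{-1-\alpha}$, $k\ge1$, with $0<\alpha<1$, we find a different
sharp threshold. We do not obtain a necessary and sufficient condition for
arbitrary rates with $m_+=\infty$.

The reason for (b) is as follows. A jump of length $k$ to the left across the
shock leaves a particle on one side and a hole on the other. There are about
$k$ such jumps. Typically the particle and the hole return at times that differ
by order $k$, and in the meantime the shock is displaced by one site. The
position of the shock should therefore have variance of order
$\sum_kk^2a(-k)$. If this is infinite, the shock cannot stay near the origin.

Several of our tools have earlier sources. The number of inversions has served
as a Lyapunov function for interfaces in \cite{BFMP,SS}. Deducing local
equilibrium from a bound on entropy production is the method of Guo,
Papanicolaou and Varadhan \cite{GPV}. Laws summed over all translations were
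used for the contact process by Swart \cite{S}. The exponential of the height
function is familiar from G\"artner's transformation \cite{G}.

Section~\ref{Construction} constructs the process and the second class
particle. Section~\ref{Interfaces} bounds the number of interfaces, which is
the estimate behind (a). Section~\ref{Second} shows that a second class
particle reaches the shock in linear time, which is the estimate behind (b).
The main result is proved in Section~\ref{Result}. Section~\ref{Applications}
contains applications to comparison theorems, to rates which depend on the
configuration, and to rates with infinite mean.

\section{Construction of the process}\label{Construction}

Attach to each ordered pair of sites $(u,v)$ an independent Poisson process of
{\it arrows} of rate $a(v-u)$. At an arrow, a particle at $u$ moves to $v$ if
$v$ is empty. This defines a Feller process with generator \eqref{gen}
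\cite{L}. We write $P_t$ for its semigroup, and we couple different initial
configurations by using the same arrows.

For $\eta\in\X_0$ and $k\ne0$ let
\[
 n_k(\eta)=\#\{x:\eta(x)=1,\ \eta(x+k)=0\},\qquad
 d(\eta)=\sum_{x\le0}\eta(x).
\]
Then
\begin{equation}\label{nk}
 n_{-k}=n_k+k\quad(k\ne0),\qquad\quad n_k\le kn_1,\quad n_k\le2d\quad(k\ge1).
\end{equation}
The identity holds because $\sum_x(\eta(x+k)-\eta(x))=k$. For the first
inequality, a particle at $x$ and a hole at $x+k$ enclose a particle followed
immediately by a hole. For the second, either the particle is in $(-\infty,0]$
or the hole is in $[1,\infty)$.

Suppose that $m_-<\infty$. The total jump rate out of $\eta\in\X_0$ is
\[
 r(\eta)=\sum_{k\ne0}a(k)n_k(\eta)\le2\|a\|\,d(\eta)+m_- .
\]
The value of $d$ can increase only by one, and only at an arrow from
$[1,\infty)$ to $(-\infty,0]$. Such arrows have total rate $m_-$. Hence the
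process on $\X_0$ is a nonexplosive Markov chain, and
\begin{equation}\label{dt}
 \E\,d(\eta_t)\le d(\eta_0)+m_-t .
\end{equation}
By conditioning on some $\X_n$ and translating, we see that an invariant
blocking measure exists if and only if this chain has an invariant probability.

Let $\eta^H(x)=\one\{x\ge1\}$. The number of inversions of $\eta\in\X_0$ is
\begin{equation}\label{W}
 W(\eta)=\sum_{k\ge1}n_k(\eta)
 =\sum_{x\ge1}x(1-\eta(x))-\sum_{x\le0}x\,\eta(x).
\end{equation}
The two expressions agree because both vanish at $\eta^H$ and both drop by one
when a particle steps one site to the right. By the second expression, a jump
from $x$ to $x+k$ changes $W$ by $-k$, and for $0<s\le1$,
\begin{equation}\label{Z}
 \sum_{\eta\in\X_0}e^{-sW(\eta)}\le2\prod_{x\ge1}(1+e^{-sx})^2\le e^{3/s}.
\end{equation}

Now let $\eta$ be any configuration with $\eta(y)=0$, and let $\eta+\delta_y$
be $\eta$ with a particle added at $y$. The processes started from $\eta$ and
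$\eta+\delta_y$ differ at time $t$ at one site $Y_t$, the position of the
{\it second class particle}. The particles of $\eta_t$ are called first class.
From the state $(\eta,y)$, the second class particle moves to $y+k$ in one of
two ways. If $\eta(y+k)=0$, it jumps there at rate $a(k)$. If $\eta(y+k)=1$, it
exchanges places with that particle at rate $a(-k)$. In particular,
\begin{equation}\label{speed}
 \E|Y_t-Y_0|\le2(m_++m_-)\,t .
\end{equation}
We write $\tilde L$ for the generator of the pair $(\eta_t,Y_t)$.

\section{A bound on the number of interfaces}\label{Interfaces}

An {\it interface} of $\eta$ is a site $x$ with $\eta(x)\ne\eta(x+1)$. A
configuration in $\X_0$ has $2n_1+1$ of them. Start the process from $\eta^H$
and set
\[
 \mu_\lambda=\lambda\int_0^\infty e^{-\lambda t}\,\P(\eta_t\in\cdot\,)\,dt,
 \qquad 0<\lambda\le1 .
\]

\begin{lemma}\label{bound}
Suppose that $\sigma<\infty$, that $0<m\le\infty$, and that $\{k:a(k)>0\}$
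generates the group $\Z$. Then $\sup_{0<\lambda\le1}\mu_\lambda(n_1)<\infty$.
\end{lemma}

Here is the idea. We have $LW=\sigma-\sum_{k\ge1}k(a(k)-a(-k))n_k$, which would
equal $\sigma-mn_1$ if the $n_k$ were all equal. They need not be, as periodic
patterns show. But the entropy production is small, so $\mu_\lambda$ is nearly
invariant under local transpositions. This makes the {\it expectations} of the
$n_k$ equal to leading order.

\medskip
\proof Write $\mu=\mu_\lambda$, $\bar n_k=\mu(n_k)$ and $U=1+\bar n_1$. These
are finite by \eqref{nk} and \eqref{dt}. Constants $C,C_k$ do not depend on
$\lambda$.

\smallskip
{\it Step 1: inversions and entropy.} The jumps to the left increase $W$ at
mean rate $\sum_{k\ge1}ka(-k)(n_k+k)\le2m_-d+\sigma$. By \eqref{dt}, the
expected total increase up to time $t$ is $O(t+t^2)$. The total decrease is no
larger, since $W\ge0=W(\eta^H)$. So all terms in
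$\E W(\eta_t)=\E\int_0^tLW(\eta_s)\,ds$ are integrable, and
$\lambda\mu(W)=\mu(LW)$. That is,
\begin{equation}\label{Wid}
 \lambda\mu(W)+\sum_{k\ge1}ka(k)\bar n_k
 =\sigma+\sum_{k\ge1}ka(-k)\bar n_k\le\sigma U .
\end{equation}
Let $h=-\sum_\eta\mu(\eta)\log\mu(\eta)$. Jensen's inequality and \eqref{Z}
give $h\le s\mu(W)+3/s$. With $s=U^{-1/2}$ we obtain
\begin{equation}\label{ent}
 \lambda h\le(\sigma+3)\,U^{1/2}.
\end{equation}

{\it Step 2: the Dirichlet form.} Let $f(\eta)=\mu(\eta)^{1/2}$ and
$f^{x,y}(\eta)=f(\eta^{x,y})$. Let $\|\cdot\|_2$ be the norm of $\ell^2(\X_0)$
for counting measure. Each map $\eta\mapsto\eta^{x,y}$ is a bijection of $\X_0$
and so preserves this norm. For $k\ne0$ define
\[
 Q_k=\sum_{\eta,x}\eta(x)(1-\eta(x+k))f(\eta)f^{x,x+k}(\eta),\qquad
 D_k=\frac12\sum_x\|f-f^{x,x+k}\|_2^2 .
\]
Expanding the square gives $D_k=\bar n_k+\bar n_{-k}-2Q_k$, and the
Cauchy--Schwarz inequality gives $Q_k\le(\bar n_k\bar n_{-k})^{1/2}$. Hence, by
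\eqref{nk},
\begin{equation}\label{Q}
 \bar n_k-Q_k=\frac{D_k-k}2,\qquad
 Q_k-\bar n_k\le
 \begin{cases}(k\bar n_k)^{1/2},&k>0,\\ 0,&k<0.\end{cases}
\end{equation}
By \eqref{Wid} and Cauchy--Schwarz,
\begin{equation}\label{tail}
 \sum_{k\ge1}a(k)(k\bar n_k)^{1/2}\le(\|a\|\sigma U)^{1/2}.
\end{equation}
Since $\mu(r)<\infty$, it follows that $\sum_ka(k)(Q_k+\bar n_k)<\infty$.

For the bounded function $g=\log(f+\varepsilon)$ we have
\[
 \mu(Lg)=\lambda\bigl(\mu(g)-g(\eta^H)\bigr)
 \ge-\lambda h/2-\lambda\log(1+\varepsilon).
\]
On the left use
$g(\eta')-g(\eta)\le(f(\eta')-f(\eta))/(f(\eta)+\varepsilon)$, and let
$\varepsilon\to0$. Dominated convergence applies by the summability just noted,
and gives
\[
 \sum_{k\ne0}a(k)(\bar n_k-Q_k)\le\lambda h/2 .
\]
Fix a finite set $\Sigma\subset\{k:a(k)>0\}$ which generates $\Z$. Use the
identity in \eqref{Q} for $k\in\Sigma$ and the inequality for $k\notin\Sigma$.
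With \eqref{ent} and \eqref{tail} this yields
\[
 \sum_{k\in\Sigma}a(k)D_k\le\sum_{k\in\Sigma}ka(k)
 +2(\|a\|\sigma U)^{1/2}+\lambda h\le CU^{1/2}.
\]
For any $j\ne0$, the transposition of $0$ and $j$ is a finite product of
transpositions of pairs $\{z,z+k\}$ with $k\in\Sigma$. Translating this product
by $x$, applying the triangle inequality and summing the squares over $x$, we
get
\begin{equation}\label{Dj}
 D_j\le C_jU^{1/2}\qquad\hbox{for every }j\ne0 .
\end{equation}

{\it Step 3: comparison of $\bar n_k$ with $\bar n_1$.} For $k\ge2$ we have
$n_k-n_1=\sum_x\varphi_x$, where
$\varphi_x(\eta)=\eta(x)(\eta(x+1)-\eta(x+k))$. This function changes sign when
the sites $x+1$ and $x+k$ are exchanged. Therefore
\[
 |\mu(\varphi_x)|
 =\frac12\Bigl|\sum_\eta\varphi_x\,\bigl(f^2-(f^{x+1,x+k})^2\bigr)\Bigr|
 \le\|f-f^{x+1,x+k}\|_2\;\mu(\varphi_x^2)^{1/2}.
\]
Also $\sum_x\varphi_x^2\le n_{k-1}+n_{1-k}\le2k(1+n_1)$. Summing over $x$ and
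using \eqref{Dj},
\begin{equation}\label{close}
 |\bar n_k-\bar n_1|\le(2D_{k-1})^{1/2}(2kU)^{1/2}\le C_kU^{3/4}.
\end{equation}

{\it Step 4: conclusion.} Because $m>0$ and $\sigma<\infty$, there is an $R$
with
\[
 m':=\sum_{|k|\le R}ka(k)-\sum_{k>R}k^2a(-k)>0 .
\]
In the equality in \eqref{Wid}, drop $\lambda\mu(W)$ and the terms with $k>R$
from the left side. Use $\bar n_k\le k\bar n_1$ for $k>R$ on the right side,
and \eqref{close} for $k\le R$ on both sides. The result is
$m'(U-1)\le\sigma+CU^{3/4}$, so $U$ is bounded uniformly in $\lambda$. \qed

\section{A Lyapunov function for the second class particle}\label{Second}

In this section $m_\pm<\infty$ and $m>0$. A second class particle far to the
left of a shock sees a low density of first class particles, so it should move
to the right. The difficulty is that it might spend most of its time near the
few particles that are there. The next lemma handles this with no information
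about their distribution.

\begin{lemma}\label{lyap}
There are an integer $R\ge1$, a constant $C$, and a function $V(\eta,y)$ which
depends on $\eta$ only through the sites of $(y,0]$, such that
$0\le V(\eta,y)\le\max(-y,0)$ and
\begin{equation}\label{drift}
 \tilde LV(\eta,y)\le\frac m8-\frac{5m}8\one\{y<0\}+C\,\one\{|y|<R\}
 +C\,e(\eta),
\end{equation}
where
\[
 e(\eta)=\sum_{-R<u\le0}\eta(u)+J(\eta),\qquad
 J(\eta)=\sum_{u\le0<v}a(v-u)\,\eta(u).
\]
\end{lemma}

The function $V$ will be the logarithm of a sum of weights attached to the
particles in $[y,0]$. Within a cluster, almost all of the weight is carried by
the rightmost particle. That particle is never blocked when it makes a short
jump to the right, so the cluster contributes a drift close to $-m$.

\medskip
\proof Let $0<q<1/2$, $R\ge1$ and $\theta>0$ be parameters to be chosen. Put
$\beta=\log(1/q)$, $\kappa=1-e^{-\theta}$ and
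$\varepsilon_R=\sum_{|k|>R}|k|a(k)$. Define
\[
 N(x)=\sum_{x<z\le0}\eta(z),\quad w(x)=e^{-\theta x}q^{N(x)},\quad
 S=\kappa\sum_{x\ge\min(y,0)}w(x),\quad V=\frac1\theta\log S .
\]
Here $N(x)=0$ for $x\ge0$. Thus $1\le S\le e^{\theta\max(-y,0)}$, which gives
the stated bounds on $V$.

If $y\ge0$, then $V=0$, and $V$ changes only when the second class particle
moves to a negative site. So $\tilde LV\le\sum_{|k|>y}|k|a(k)$. This is at most
$m_++m_-$, and it is at most $\varepsilon_R$ if $y\ge R$.

From now on let $y<0$, and let ${\cal P}=\{u\in(y,0]:\eta(u)=1\}$. For $x>y$,
the difference $w(x)-e^{-\theta}w(x-1)$ equals $(1-q)w(x)$ if $x\in{\cal P}$
and vanishes otherwise. Summing over $x>y$ gives
\begin{equation}\label{pi}
 S=\sum_{u\in{\cal P}\cup\{y\}}\pi(u),\qquad
 \pi(y)=w(y),\quad \pi(u)=(1-q)w(u)\ \ (u\in{\cal P}).
\end{equation}
We shall use the facts
\begin{equation}\label{ww}
 w(x-j)\le e^{\theta j}q^{\eta(x)}w(x)\quad(x\le0,\ j\ge1),\qquad
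 \kappa\sum_{j=1}^ke^{\theta j}=e^{\theta k}-1,
\end{equation}
and the bound $\Delta V\le\Delta S/(\theta S)$ for the increments in any
transition.

\smallskip
{\it Transitions which increase $S$.} A move of the second class particle to
the right only deletes terms from $S$. A jump of a first class particle which
does not involve $y$ can increase $S$ only by decreasing some $N(x)$ with
$x\ge y$. This leaves four types of transition.
\begin{enumerate}
\item The second class particle jumps to $y-k$, at rate at most $a(-k)$. New
terms are added to $S$, and $\Delta S\le\pi(y)(e^{\theta k}-1)$ by \eqref{ww}.
\item It exchanges places with a particle at $y-k$, at rate at most $a(k)$.
The site $y$ is now occupied by a first class particle, so
$\Delta S\le q\,\pi(y)(e^{\theta k}-1)$.
\item A particle at $u\in{\cal P}$ jumps to $u-k\ne y$, at rate at most
$a(-k)$. Then $N$ drops by one on $[u-k,u)$, and
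\begin{equation}\label{three}
 \Delta S=\kappa(q^{-1}-1)\sum_{\max(u-k,y)\le x<u}w(x)
 \le\pi(u)(e^{\theta k}-1).
\end{equation}
\item A first class particle jumps from $(-\infty,0]$ to $[1,\infty)$. The
total rate is at most $J(\eta)$, and $\Delta V\le\beta/\theta$.
\end{enumerate}
By \eqref{pi} and the bound $e^{\theta k}-1\le\theta ke^{\theta k}$, types
1--3 with $k\le R$ contribute at most $e^{\theta R}(m_-+qm_+)$ to $\tilde LV$.
In types 1 and 2 we have $\Delta V\le k$, so the terms with $k>R$ contribute at
most $\varepsilon_R$.

For type 3 with $k>R$, sum the equality in \eqref{three} over $u\in{\cal P}$.
The sum is at most $\kappa q^{-1}\sum_{x\ge y}w(x)(N(x)-N(x+k))$. Now
\[
 \beta\,(N(x)-N(x+k))=\theta k+\log\frac{w(x+k)}{w(x)}
 \le\theta k+\frac{w(x+k)-w(x)}{w(x)},
\]
and $\sum_{x\ge y}(w(x+k)-w(x))\le0$. So the sum is at most
$\theta kS/(q\beta)$, and these transitions contribute at most
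$\varepsilon_R/(q\beta)$. Thus types 1--4 together contribute at most
\begin{equation}\label{up}
 e^{\theta R}(m_-+qm_+)+\Bigl(1+\frac1{q\beta}\Bigr)\varepsilon_R
 +\frac\beta\theta J(\eta).
\end{equation}

{\it Transitions which decrease $S$.} Suppose in addition that $y\le-R$ and
that $\eta$ vanishes on $(-R,0]$. Then $u+R\le0$ for each
$u\in{\cal P}\cup\{y\}$. Call such a $u$ {\it free} if $\eta$ vanishes on
$(u,u+R]$. For $1\le k\le R$, a free particle jumps to $u+k$ at rate $a(k)$.
On $[u,u+k)$ we have $w(x)=e^{-\theta(x-u)}w(u)$, so for a particle of either
class this jump gives
\[
 \Delta S=-\pi(u)(1-e^{-\theta k})\le-\theta ke^{-\theta R}\pi(u).
\]
If $u$ is not free, the next particle $u'\in{\cal P}$ to its right is within
distance $R$. Then $\pi(u)\le qe^{\theta R}\pi(u')/(1-q)$ by \eqref{ww}. The
map $u\mapsto u'$ is injective, so the particles which are not free have total
weight at most $2qe^{\theta R}S$. The jumps of the free particles therefore
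contribute at most
\begin{equation}\label{down}
 -(1-2qe^{\theta R})\,e^{-\theta R}\sum_{k=1}^Rka(k).
\end{equation}

{\it Choice of parameters.} Add \eqref{up} and \eqref{down}, omitting the term
in $J$. If we let $\theta\to0$, then $R\to\infty$, then $q\to0$, this sum tends
to $m_--m_+=-m$. So we can fix $q$, then $R$, then $\theta$, so that the sum is
at most $-m/2$ and $\varepsilon_R\le m/8$. This proves \eqref{drift} when
$y\ge0$, and when $y\le-R$ and $\eta$ vanishes on $(-R,0]$. In the remaining
cases $-R<y<0$ or $e(\eta)\ge1$, and \eqref{drift} follows from \eqref{up} by
taking $C$ large. \qed

\begin{lemma}\label{visit}
Let $\nu$ be an invariant profile measure and let $\eta_0$ have law $\nu$.
There are positive constants $\ell,c_0,C_0$ with the following property. Let
$y\in\Z$, and let $A\subset\{\eta:\eta(y)=0\}$ satisfy $\nu(A)\ge2/3$. On the
event $\eta_0\in A$, start a second class particle at $y$. Then for all
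$t\ge0$,
\[
 \int_0^t\P(\eta_0\in A,\ |Y_s|\le\ell)\,ds\ge c_0t-C_0|y| .
\]
\end{lemma}

\proof Let $\hat\eta(x)=1-(\eta+\delta_y)(-x)$. Exchanging particles with holes
and reflecting space turns an arrow $u\to v$ into an arrow $-v\to-u$, which has
the same rate. So the map $(\eta,y)\mapsto(\hat\eta,-y)$ preserves the coupled
dynamics. For an integer $b\ge1$ put
\[
 V_b(\eta,y)=V\bigl(\eta(\cdot-b),\,y+b\bigr)
 +V\bigl(\hat\eta(\cdot-b),\,-y+b\bigr).
\]
Then $0\le V_b\le|y|$. Apply \eqref{drift} to both terms, noting that $e$ is
increasing and that $\hat\eta(x)\le1-\eta(-x)$. With $\ell=b+R$ and
$C'=2C+m$, we get
\begin{equation}\label{two}
 \tilde LV_b\le-\frac{3m}8+C'\,\one\{|y|\le\ell\}+C\,e_b(\eta),
\end{equation}
where $e_b(\eta)=e(\eta(\cdot-b))+e(1-\eta(b-\cdot))\ge0$. Moreover
\[
 \nu(e_b)\le(R+m_+)\Bigl[\sup_{x\le-b}\nu(\eta(x)=1)
 +\sup_{x\ge b}\nu(\eta(x)=0)\Bigr].
\]
Since $\nu$ is a profile measure, we can fix $b$ with $C\nu(e_b)\le m/8$.

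Apply Dynkin's formula to $V_b$, stopping when $|Y_s|$ first exceeds $n$. This
is legitimate because, before that time, $V_b$ depends on finitely many sites
and the jumps of $Y$ have finite mean. Use \eqref{two}, whose right side is
bounded, and let $n\to\infty$. Since $V_b\ge0$ and each $\eta_s$ has law $\nu$,
\[
 0\le|y|-\frac{3m}8\,\nu(A)\,t
 +C'\int_0^t\P(\eta_0\in A,\ |Y_s|\le\ell)\,ds+\frac m8\,t .
\]
The lemma follows with $c_0=m/(8C')$ and $C_0=1/C'$. \qed

\section{Proof of the main result}\label{Result}

\noindent{\bf Proof of Theorem~\ref{main}(a).}
Suppose that $\{k:a(k)>0\}$ generates $g\Z$. On the $g$ cosets of $g\Z$ we see
independent exclusion processes with rates $a(g\,\cdot)$, and a product of
invariant blocking measures for these is an invariant blocking measure for
$\eta_t$. So we may assume that $g=1$. By Lemma~\ref{bound}, the expected
number of interfaces under $\mu_\lambda$ is at most a constant $K$.

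We do not try to prove that the $\mu_\lambda$ are tight on $\X_0$. Instead, let
$\Theta_\lambda$ be the sum of all the translates of $\mu_\lambda$. The sets
$B_x=\{\eta:\eta(x)\ne\eta(x+1)\}$ are compact and open, they cover the set
$\Omega'$ of nonconstant configurations, and $\Theta_\lambda(B_x)\le K$. By a
diagonal argument there are a sequence $\lambda\to0$ and a translation
invariant measure $\Theta$ on $\Omega'$ with the following property:
$\Theta_\lambda(F)\to\Theta(F)$ for every continuous $F$ which vanishes outside
finitely many of the $B_x$. We show that the restriction of $\Theta$ to $\X_0$
is finite, invariant and nonzero.

\smallskip
{\it Finiteness.} Each $\xi\in\X_0$ has a translate in $B_0$, and distinct
elements of $\X_0$ have no translate in common. So
$\Theta(\X_0)\le\Theta(B_0)\le K$.

\smallskip
{\it Invariance.} By its definition $\mu_\lambda$ satisfies
$\mu_\lambda P_t\le e^{\lambda t}\mu_\lambda$, and hence
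$\Theta_\lambda P_t\le e^{\lambda t}\Theta_\lambda$. Let $F\ge0$ be as above,
and let $\chi_n$ be the indicator of $\bigcup_{|x|\le n}B_x$. Since $P_tF$ is
continuous,
\[
 \Theta(\chi_nP_tF)=\lim\Theta_\lambda(\chi_nP_tF)
 \le\lim e^{\lambda t}\Theta_\lambda(F)=\Theta(F).
\]
Let $n\to\infty$, and then take for $F$ the indicators of cylinder sets
decreasing to a point $\xi\in\X_0$. This gives
\[
 \sum_{\eta\in\X_0}\Theta(\{\eta\})P_t(\eta,\{\xi\})\le\Theta(\{\xi\}).
\]
The chain does not explode, so both sides have the same finite sum over
$\xi\in\X_0$. Equality therefore holds for every $\xi$.

\smallskip
{\it Positivity.} Suppose that $\Theta(\X_0)=0$, so that $\Theta(\X)=0$. For a
finite word $\omega$ in the letters $0,1$, possibly empty, and for $j\ge1$, let
$[\omega]_j$ be the cylinder set on which the word $0^j\omega1^j$ appears with
its first $j$ letters on $(-j,0]$. These sets have finite measure and decrease
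to a point of $\X$, so $\Theta([\omega]_j)\to0$ as $j\to\infty$. Fix an integer
$n\ge2K$. Choose $1=j_0<j_1<\dots<j_n$ successively so that
\begin{equation}\label{words}
 \sum_{|\omega|\le nj_i}\Theta([\omega]_{j_{i+1}})<\frac1{4n},
 \qquad 0\le i<n .
\end{equation}

Consider an $\eta\in\X_0$ with at most $n$ interfaces. It consists of an
infinite run of zeros, at most $n-1$ finite runs, and an infinite run of ones.
So for some $i<n$, no run has its length in $(j_i,j_{i+1}]$. Call a run long if
its length exceeds $j_{i+1}$. Somewhere a long run of zeros is followed by a
long run of ones with no other long run between them. Hence $\eta$ contains a
word $0^{j_{i+1}}\omega1^{j_{i+1}}$ with $|\omega|\le nj_i$.

By Markov's inequality such $\eta$ have $\mu_\lambda$-probability at least
$1/2$. Also $\Theta_\lambda([\omega]_j)$ is the expected number of occurrences
of $0^j\omega1^j$ under $\mu_\lambda$. Therefore
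\[
 \sum_{i<n}\ \sum_{|\omega|\le nj_i}\Theta_\lambda([\omega]_{j_{i+1}})
 \ge\frac12 .
\]
In the limit this contradicts \eqref{words}. So $\Theta(\X_0)>0$, and the
normalized restriction of $\Theta$ to $\X_0$ is an invariant blocking measure.
\qed

\noindent{\bf Proof of Theorem~\ref{main}(b).}
Let $\nu$ be an invariant probability on $\X_0$. A state $\eta$ can be entered
by a jump of displacement $k$ from exactly $n_{-k}(\eta)$ states. By
\eqref{nk}, the rates of all transitions into $\eta$ add up to $r(\eta)+m$. At
a state of maximal probability the balance equation gives
$\nu(\eta)r(\eta)\le\nu(\eta)(r(\eta)+m)$, so $m\ge0$. If $m=0$, every
predecessor of a maximizer is again a maximizer. In this case $a(k)>0$ for some
$k>0$, and $n_{-k}\ge k$, so every state has a predecessor with larger $W$.
There would then be infinitely many maximizers, which is impossible. Hence
$m>0$.

Now suppose that $m>0$ and that $\nu$ is an invariant profile measure. Let
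$\eta_0$ have law $\nu$, take $\ell,c_0,C_0$ from Lemma~\ref{visit}, and put
$G(\eta)=\sum_{|x|\le\ell}\eta(x)$. We first estimate the effect on $G$ of one
additional long jump to the left. Set
\[
 \delta=\frac{c_0}{8(m_++m_-)},\qquad
 \gamma=\min\Bigl(\frac14,\frac{c_0\delta}{4C_0}\Bigr),\qquad
 I_k=\Z\cap[-\gamma k,-\gamma k/2].
\]
Choose $k_0\ge4\ell$ so large that the following holds for all $k\ge k_0$:
$|I_k|\ge\gamma k/4$, and for $v\in I_k$ and $u=v+k$ the set
$A=\{\eta:\eta(v)=0,\ \eta(u)=1\}$ has $\nu(A)\ge2/3$.

Fix such $k,v,u$, and let $\eta'_s$ be the process with an extra arrow $u\to v$
at time $0$. If $\eta_0\notin A$, then $\eta'_s=\eta_s$. If $\eta_0\in A$, then
$\eta'_0+\delta_u=\eta_0+\delta_v$, and so
\[
 \eta'_s+\delta_{Z_s}=\eta_s+\delta_{Y_s}.
\]
Here $Y$ is a second class particle for $\eta$ started at $v$, and $Z$ is a
second class particle for $\eta'$ started at $u$. Thus
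\[
 \E[G(\eta'_s)-G(\eta_s)]
 =\P(\eta_0\in A,\ |Y_s|\le\ell)-\P(\eta_0\in A,\ |Z_s|\le\ell).
\]
Integrate over $0<s<\delta k$. By Lemma~\ref{visit}, the first term gives at
least $c_0\delta k-C_0\gamma k\ge3c_0\delta k/4$. Since $u-\ell\ge k/2$, the
second probability is at most $4(m_++m_-)s/k$ by \eqref{speed}, and its
integral is at most $c_0\delta k/4$. Hence
\begin{equation}\label{effect}
 \int_0^{\delta k}\E[G(\eta'_s)-G(\eta_s)]\,ds\ge\frac{c_0}2\,\delta k .
\end{equation}

Fix $n\ge k_0$ and let $T=\delta n$. Let $M$ be the total number of arrows
$v+k\to v$ which occur at a time $T-s$, where $k_0\le k\le n$, $v\in I_k$ and
$0<s<\delta k$. Then $M$ is a Poisson variable with mean
\[
 \Lambda=\sum_{k=k_0}^na(-k)\,|I_k|\,\delta k
 \ge\frac{\gamma\delta}4\sum_{k=k_0}^nk^2a(-k).
\]
The Mecke formula \cite[Theorem 4.1]{LP} states that a Poisson process $\Pi$
with intensity measure $\iota$ satisfies
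$\E\sum_{z\in\Pi}F(z,\Pi)=\int\E F(z,\Pi\cup\{z\})\,\iota(dz)$ for measurable
$F\ge0$. Apply it to the arrows, conditionally on $\eta_0$. The configuration
at time $T-s$ has law $\nu$ and is independent of the later arrows. So
\[
 \E[(M-\Lambda)G(\eta_T)]
 =\sum_{k=k_0}^na(-k)\sum_{v\in I_k}
 \int_0^{\delta k}\E[G(\eta'_s)-G(\eta_s)]\,ds\ \ge\ \frac{c_0}2\Lambda,
\]
by \eqref{effect}. The left side is at most $(2\ell+1)\Lambda^{1/2}$ by the
Cauchy--Schwarz inequality. Thus $\Lambda\le(2(2\ell+1)/c_0)^2$ for every $n$,
and $\sigma<\infty$. \qed

\noindent{\bf Proof of Corollary~\ref{class}.}
If $\sigma=\infty$, Theorem~\ref{main}(b) excludes the second alternative in
(D). If $\sigma<\infty$, Theorem~\ref{main}(a) provides an invariant blocking
measure. This is a mixture of extremal invariant measures which give full mass
to $\X$, while $\nu_\rho(\X)=0$ for all $\rho$. So the second alternative
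holds, and its profile measure is blocking. Finally, the limits of the density
at $\pm\infty$ force an invariant profile measure to give weight zero to the
$\nu_\rho$ in its extremal decomposition. \qed

\section{Applications}\label{Applications}

The conditions $m>0$ and $\sigma<\infty$ are monotone in each individual rate.
So when the comparison process has a finite first moment, only the case $j=k$
of \eqref{fls} is needed.

\begin{cor}
Suppose that $\sum_k|k|\bar a(k)<\infty$ and that the process with rates
$\bar a$ has an invariant blocking measure. If $a(k)\ge\bar a(k)$ and
$a(-k)\le\bar a(-k)$ for all $k\ge1$, then the process with rates $a$ has one
too.
\end{cor}

\proof Apply Theorem~\ref{main}(b) to $\bar a$ and Theorem~\ref{main}(a) to
$a$. \qed

Theorem~\ref{main} also supplies comparison processes for the general theorem
of \cite{FLS}. Consider continuous jump rates $p(x,y;\eta)\le1$ which vanish
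unless $\eta(x)=1$ and $\eta(y)=0$, and which have a finite sum over $x,y$ for
each $\eta\in\X$. Theorem 4.1 of \cite{FLS} implies that the existence of an
invariant blocking measure passes from such rates $\bar p$ to such rates $p$
under the following condition. Whenever both jumps are allowed by the exclusion
rule, $p(x,y;\eta)\ge\bar p(\bar x,\bar y;\bar\eta)$ if
$\bar x\le x<y\le\bar y$, and the reverse inequality holds if
$y\le\bar y<\bar x\le x$.

\begin{cor}
Let $p$ be as above. Suppose that $a\le1$, that $a(k)$ and $a(-k)$ are
nonincreasing in $k\ge1$, and that $\sigma<\infty$ and $m>0$. Suppose that for
all allowed jumps,
\[
 p(x,x+k;\eta)\ge a(k)\quad\hbox{and}\quad p(x,x-k;\eta)\le a(-k),
 \qquad k\ge1 .
\]
Then the process with rates $p$ has an invariant blocking measure.
\end{cor}

\proof Let $\bar p$ be the rates in \eqref{gen}. They satisfy the comparison
inequalities because $a$ is monotone, and they have an invariant blocking
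measure by Theorem~\ref{main}(a). \qed

Our last result concerns $m_+=\infty$. Displaced particles then return faster
than linearly, and a heavier left tail can be tolerated. For example, the rates
$a(k)=k^{-3/2}$, $a(-k)=k^{-3}$, $k\ge1$, have an invariant blocking measure
although $\sigma=\infty$.

\begin{prop}
Suppose that $m_-<\infty$ and that
$c_1k^{-1-\alpha}\le a(k)\le c_2k^{-1-\alpha}$ for all $k\ge1$, where $c_1>0$
and $0<\alpha<1$. Then an invariant blocking measure exists if and only if
$\sum_{k\ge1}k^{1+\alpha}a(-k)<\infty$.
\end{prop}

\proof If $m_-=0$, then $\eta^H$ is absorbing, so assume that $m_->0$. Since
$a(1)>0$, the state $\eta^H$ can be reached from every state of $\X_0$. The
question is therefore whether it is positive recurrent.

Suppose that the sum is finite, and let $\Delta=\sum_{k\ge1}ka(k)n_k$. An
inversion at distance $k$ forces $W\ge k$, so $n_k=0$ for $k>W$. Then
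\eqref{W} gives $\Delta\ge c_1W^{1-\alpha}$. Next, if $\eta(x)=1$ and
$\eta(x+1)=0$, then considering the two possible values of $\eta(x+1+j)$ shows
that
\[
 n_1\le n_{j+1}+n_{-j}=n_{j+1}+n_j+j,\qquad j\ge1 .
\]
Multiply by $j^{-\alpha}$ and sum over a long initial range of $j$. Since
$\sum j^{-\alpha}=\infty$, we get $n_1\le\varepsilon\Delta+C_\varepsilon$ for
every $\varepsilon>0$. We have $a(-k)\le a(k)/4$ for large $k$, and
$n_k\le kn_1$ for the remaining $k$. It follows that
$\sum_{k\ge1}ka(-k)n_k\le\Delta/2+C$. By concavity and \eqref{nk}, for
$W\ge1$,
\[
 L(W^\alpha)\le\alpha W^{\alpha-1}\Bigl(C-\frac\Delta2\Bigr)
 +\sum_{k\ge1}ka(-k)\bigl[(W+k)^\alpha-W^\alpha\bigr].
\]
The bracket is at most $k^\alpha$, so the last sum is bounded and tends to zero
as $W\to\infty$. Thus $L(W^\alpha)\le-\alpha c_1/4$ outside a finite set, and
Foster's criterion gives positive recurrence.

Conversely, let $k\ge4$. At least $k/2$ of the jumps of length $k$ out of
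$\eta^H$ land at a site $v\le-k/4$. The particle which made such a jump must
travel more than $k/4$ to the right before the chain returns to $\eta^H$. It
jumps $j$ sites to the right at rate at most $a(j)$. So the probability that it
covers this distance by time $t$ is at most
\[
 \frac{4t}k\sum_{j\ge1}a(j)\min(j,k/4)\le Ctk^{-\alpha}.
\]
The expected time needed is therefore at least $ck^\alpha$, for some $c>0$.
Hence the mean return time to $\eta^H$ is at least
$(c/2m_-)\sum_{k\ge4}k^{1+\alpha}a(-k)$, and positive recurrence forces this
sum to be finite. \qed

\end{document}
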